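\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{lmodern}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{defn}{Definition}
\newtheorem{obs}{Observation}
\newtheorem{fact}{Fact}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\def\O{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pr}{\mathsf{P}}
\newcommand{\ex}{\mathsf{E}}
\newcommand{\rank}{\mathrm{R}}
\newcommand{\estrank}{\hat{\mathrm{R}}}
\newcommand{\cls}{\mathcal{C}}

\title{Optimal Relative Error Streaming Quantiles\\ with Full Mergeability via Charged Lists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent
A relative-error quantile sketch of $N$ items estimates the rank of any given query within a factor of $1\pm\eps$, except with probability $\delta$. We design a comparison-based, fully mergeable sketch of size
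$$
\O\left(\eps^{-1}\cdot\log(\eps N)\cdot\log\log\delta^{-1}\right).
$$
The best previous bound, due to Domes and Vesel\'y~\cite{DV26}, is larger by a factor of $\log\eps^{-1}+\log\log(\eps N)+\log\log\delta^{-1}$, and our bound is new even for streams and constant $\delta$. The same construction gives a deterministic sketch of size $\O(\eps^{-1}\log^2(\eps N))$, which closes the gap between the upper bound of Zhang and Wang and the lower bound of Cormode and Vesel\'y.

We also prove that every randomized comparison-based streaming algorithm must store $\Omega(\eps^{-1}\log(\eps N)\cdot\min\{\log\log\delta^{-1},\log(\eps N)\})$ items. Thus the space complexity in the comparison model is determined up to a constant factor in all three parameters.

\section{Introduction}\label{intro}

The rank $\rank(y)$ of an item $y$ in a dataset is the number of data items that are at most $y$. A quantile sketch is a small data structure from which ranks can be estimated. It has \emph{relative error} $\eps$ if the estimate for $y$ is within $\eps\rank(y)$ of the truth, so that it is most precise at one end of the distribution. It is \emph{fully mergeable}~\cite{ACH13} if its size and error bounds hold whenever it is assembled from single items by pairwise merges, in any pattern. Processing a stream is the special case in which every merge adds one item.

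ReqSketch~\cite{ReqSketch} has both properties and uses space $\O(\eps^{-1}\log^{1.5}(\eps N)\sqrt{\log\delta^{-1}})$, where $\delta$ is the failure probability for one query. Domes and Vesel\'y~\cite{DV25} introduced adaptive compactors and used them to obtain essentially the same bound with a simpler proof of mergeability. For streams, Gribelyuk, Sawettamalya, Wu, and Yu~\cite{GSWY25} achieved space
$$
\O\left(\eps^{-1}\log(\eps N)\cdot\log\eps^{-1}\cdot(\log\log N+\log\eps^{-1})\cdot(\log\log\delta^{-1})^3\right).
$$
The best bound so far, for streams as well as for merges, is the recent
$$
\O\left(\eps^{-1}\log(\eps N)\cdot\log\log\delta^{-1}\cdot(\log\eps^{-1}+\log\log(\eps N)+\log\log\delta^{-1})\right)
$$
of Domes and Vesel\'y~\cite{DV26}. For deterministic comparison-based algorithms, the space is known to lie between $\Omega(\eps^{-1}\log^2(\eps N))$~\cite{CV20} and $\O(\eps^{-1}\log^3(\eps N))$~\cite{ZW07}. The deterministic lower bound carries over to randomized algorithms when $\delta$ is so small that the random bits can be fixed, for example when $\delta<1/N!$. That argument does not apply to moderate values such as $\delta=1/N$, where we are aware only of the offline lower bound of $\Omega(\eps^{-1}\log(\eps N))$; see~\cite{ReqSketch}.

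We close these gaps. Our main result (Theorem~\ref{mainthm}) is a fully mergeable sketch of worst-case size $\O(\eps^{-1}\log(\eps N)\log\log\delta^{-1})$ that needs no advance knowledge of $N$. For constant $\delta$, it matches the offline lower bound. Theorem~\ref{lowerthm} shows that it is optimal among comparison-based algorithms in the whole range $2^{-\eps N}\le\delta\le1/3$, for $\eps$ below an absolute constant. For smaller $\delta$, the optimum is attained by a deterministic version of size $\O(\eps^{-1}\log^2(\eps N))$ (Theorem~\ref{detthm}). Like the algorithm of~\cite{ZW07}, this version needs an upper bound on $N$ for merging, but not for streaming.

The sketch is built from a simple structure that we call a \emph{charged list}. A single such list already gives a deterministic, fully mergeable sketch with \emph{additive} error $\eps N$ in the optimal space $\O(\eps^{-1}\log(\eps N))$, again given an upper bound on $N$ (Theorem~\ref{addthm}).

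\subsubsection*{Organization of the paper}
Sections~\ref{overview} and~\ref{related} give the main ideas and further background, and Section~\ref{prelim} fixes notation. Section~\ref{description} defines the sketch and proves the basic properties of charged lists. Section~\ref{analysis} proves the main theorem and Section~\ref{lower} the lower bound. Section~\ref{deterministic} treats deterministic sketches, and Section~\ref{conclusions} lists what remains open.

\subsection{Technical overview}\label{overview}

As in~\cite{KLL,ReqSketch}, items are kept on levels, and an item on level $h$ has weight $2^h$. Our compactions involve just two neighboring items $x<x'$ of a level. A random one of them is promoted and the other is discarded. This affects a query $y$ only if $y$ lies in the \emph{gap} $[x,x')$. The task is to choose the gaps so that no query is hit too often.

We give each gap a \emph{price}, determined by the weights of its endpoints, and a \emph{charge}. A gap is compacted when its charge reaches its price. When too many gaps are stored, we sort them, split them into sections of $K$ gaps, and add charge so that each section gets twice as much as the preceding one. Whatever the gap containing $y$ receives, the gaps entirely below $y$ then receive $\Omega(K)$ times as much. The exception is the first section, whose share is negligible once there are $\Theta(\log(\eps N))$ sections. On the other hand, all the charge ever placed below $y$ is bounded by the prices of the items below $y$ (Lemma~\ref{deposit}). So the total price of the compactions that hit $y$ is an $\O(1/K)$ fraction of the total price of the items below $y$. A merge simply adds the charges, and the argument is unaffected.

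Treating higher sections exponentially more often is the idea behind the compaction schedule of ReqSketch~\cite{ReqSketch}. Attaching the state of the schedule to items comes from~\cite{DV25}, and letting several levels share their space comes from~\cite{GSWY25} and is also used in~\cite{DV26}. The difference here is that levels have no capacities. The sections are cut from one sorted sequence that contains the gaps of many levels, so the items of one level can pay for compactions on another.

To get the factor $\log\log\delta^{-1}$, we follow the idea of~\cite{KLL} to replace the top $J=\Theta(\log\log\delta^{-1})$ levels with a deterministic summary. Which levels are at the top now depends on the query. We therefore feed a deterministic summary, called a \emph{digest}, from every $J$-th level. A digest is also a charged list, in which the lighter endpoint of a gap is absorbed by the heavier one. Every such move at least doubles the weight of the item that carries the moved mass, so each unit of mass moves only $\O(J)$ times. Sections of size $\O(J/\eps)$ then suffice.

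For the lower bound, we use the recursive stream of Cormode and Vesel\'y~\cite{CV20}, in which the second half of the items is placed between two consecutive items of the first half. As in the revised version of~\cite{CV20}, we bound the space averaged over time, so that the bounds for different scales of rank add up. Their adversary inspects the memory of the algorithm, which we cannot do. We instead make one binary decision per node of the recursion, based on expected values only. The rank of the final query is then a sum of $\O(\log\delta^{-1})$ terms that remain independent given everything the algorithm has seen. With probability well above $\delta$, they all deviate in the same direction.

\subsection{Related work}\label{related}

For additive error, the deterministic Greenwald--Khanna summary~\cite{GK} uses space $\O(\eps^{-1}\log(\eps N))$, which is optimal in the comparison model~\cite{CV20}. Our digests resemble it in that they contract neighboring items. It is not known to be fully mergeable~\cite{ACH13,DV26}, and the mergeable summary of Manku, Rajagopalan, and Lindsay~\cite{MRL} takes space $\O(\eps^{-1}\log^2(\eps N))$. With randomization, space $\O(\eps^{-1}\log\log\delta^{-1})$ is achievable on streams~\cite{KLL}. Algorithms that use the binary representation of the items, such as~\cite{CKMS06} for relative error and~\cite{GSW24} for additive error, lie outside the comparison model. Finally, raising charges until one of them reaches a price is familiar from online algorithms, for instance from Young's file caching algorithm~\cite{You02}.

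\section{Preliminaries}\label{prelim}

We use the following conventions.
\begin{itemize}
\item The input consists of $N$ items from a totally ordered universe $\mathcal U$. We take them to be distinct. Equal items can be told apart by their positions in the input, where a merge shifts the positions in one sketch by the input size of the other.
\item $\rank(y)$ is the number of input items $x\le y$, and $\estrank(y)$ is the estimate of the sketch.
\item A sketch is built along a \emph{merge tree}, a binary tree with one input item in each leaf. The input, the tree, and the query do not depend on the random bits.
\item Space is counted in words. A word holds an item, a parameter, or $\O(\log N)$ bits.
\item Logarithms are binary. Inside asymptotic bounds, each logarithm is taken to be at least~$1$.
\end{itemize}

We need the following standard form of Azuma's inequality.

\begin{fact}\label{azuma}
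Let $\sigma_1,\dots,\sigma_r$ be independent uniform signs, and let $a_i$ be a function of $\sigma_1,\dots,\sigma_{i-1}$. If always $\sum_i a_i^2\le V$, then for every $\lambda>0$,
$$
\pr\Bigl[\,\max_j\Bigl|\sum_{i\le j}a_i\sigma_i\Bigr|>\lambda\Bigr]\le2\exp\left(-\frac{\lambda^2}{2V}\right).
$$
\end{fact}

\noindent
It is the maximal inequality for the supermartingales $\exp\bigl(\sum_{i\le j}(\theta a_i\sigma_i-\theta^2a_i^2/2)\bigr)$ with $\theta=\pm\lambda/V$.

\section{Description of the Algorithm}\label{description}

Given $0<\eps<1$ and $0<\delta\le1/2$, we set
$$
k=2\lceil256/\eps\rceil,\qquad J=20+4\lceil\log\log\delta^{-1}\rceil,\qquad\Delta=Jk/2 .
$$
These parameters never change. We have not tried to optimize the constants.

\subsubsection*{Basic sketch design}
A sketch stores the number $n$ of items that it summarizes, and it has \emph{levels} $h=0,1,2,\dots$. Level $h$ consists of a set $Q_h$, called the \emph{head}, and a list $A_h$. Their items have weight $2^h$. We write $\mu_h$ for the smallest item of $Q_h$, with $\mu_h=\infty$ if $Q_h$ is empty.

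For $t\ge0$, the levels $Jt,\dots,J(t+1)-1$ form \emph{band} $t$. This band also has a list $D_t$, called the \emph{digest}, and a set $F_t$ of \emph{frozen} items. Items in $D_t$ and $F_t$ carry individual weights. All the lists $A_h$ and $D_t$ are charged lists, defined in Section~\ref{lists}. Empty parts of the sketch are not stored.

\subsubsection*{Merging two sketches and stream updates}
The sketch of a single item holds this item in $Q_0$. To merge two sketches, we add their values of $n$ and unite the corresponding heads, lists, and frozen sets. We then apply the rules of Section~\ref{rules}. A stream update is a merge with a single-item sketch.

\subsubsection*{Answering queries}
Band $t$ is \emph{usable} for a query $y$ if $y<\mu_{J(t+2)}$ and $F_t$ contains fewer than $k$ items $x\le y$. Every sufficiently high band is usable. Let $t$ be the lowest usable band. We return as $\estrank(y)$ the total weight of the items $x\le y$ in
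$$
Q_0,\dots,Q_{Jt},\qquad A_0,\dots,A_{Jt-1},\qquad D_t,\qquad F_t .
$$

\subsection{Charged lists}\label{lists}

A \emph{charged list} is a sequence of items $x_1<\dots<x_m$, each with a \emph{price} $c(x_i)\ge1$. In our sketch, an item of weight $w$ in a list of band $t$ has price $2^tw$. The price of an item may grow while the item is in the list, but it never drops.

The intervals $[x_i,x_{i+1})$ are the \emph{gaps} of the list, and each gap has a nonnegative \emph{charge}. We regard the charges as a function $u$ on $\mathcal U$, where $u(y)$ is the charge of the gap containing $y$, or $0$ if there is no such gap. The price of a gap is the smaller of the prices of its endpoints. A gap is \emph{ready} if its charge is at least its price. The list operations treat charges as follows.
\begin{itemize}
\item \emph{Inserting} an item leaves the function $u$ unchanged. In particular, both parts of a split gap get its full charge.
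\item \emph{Uniting} two lists adds their functions $u$.
\item \emph{Deleting} an item $x$ joins the gaps on its two sides. If their charges were $u^-$ and $u^+$, the new gap has charge $\max\{0,\,\min(u^-,u^+)-c(x)\}$. If $x$ is the first or the last item, its gap (if any) disappears with its charge.
\end{itemize}

\subsubsection*{Classes, sections, and ticks}
The lists of a sketch are divided into $J+2$ \emph{classes}, each with a \emph{section size} $K$. For each residue $r$ modulo $J$, the lists $A_h$ with $h\equiv r$ form a \emph{level class} with $K=k$. The digests $D_t$ with even $t$ form one \emph{digest class} and those with odd $t$ form another, both with $K=Jk$.

All gaps of a list except the last one are \emph{active}. A class is \emph{full} if its lists together have at least $KB$ active gaps, where
$$
B=3\lceil\log\max(2,n/k)\rceil+5 .
$$
A \emph{tick} of a full class sorts its active gaps by increasing left endpoint and splits the first $KB$ of them into consecutive \emph{sections} $1,\dots,B$ of $K$ gaps each. It then adds $2^{b-B}$ to the charge of every gap in section $b$, for all $b$.

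\subsection{The maintenance rules}\label{rules}

After uniting two sketches, we repeatedly apply the first applicable rule below, until none applies. If a rule applies in several places, we take the lowest index and then the leftmost position.

\begin{enumerate}[label=(R\arabic*)]
\item\label{overflow} \textbf{Overflow.} If $|Q_h|>k$, move the largest item of $Q_h$ to $A_h$. If $h=Jt$, also insert a copy of it with weight $2^h$ into $D_t$.
\item\label{truncate} \textbf{Truncation.} If $D_t$ has an item $x\ge\mu_{J(t+2)}$, delete it. If $|F_t|>k$, discard the largest item of $F_t$.
\item\label{freeze} \textbf{Freezing.} If an item of $D_t$ has weight at least $2^{J(t+2)}$, delete it from $D_t$ and add it to $F_t$ with the same weight.
\item\label{compact} \textbf{Compaction.} If a gap $[x,x')$ of $A_h$ is ready or has $x\ge\mu_{h+\Delta}$, delete $x$ and then $x'$, and add one of them, chosen by a fair coin, to $Q_{h+1}$. The compaction is \emph{paid} if the gap was ready, and \emph{free} otherwise.
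\item\label{contract} \textbf{Contraction.} If a gap of $D_t$ is ready, delete its lighter endpoint (the left one in case of a tie) and add its weight to the other endpoint.
\item\label{tick} \textbf{Tick.} If a class is full, perform a tick of this class.
\end{enumerate}

An item \emph{arrives} at level $h$ when it is put into $Q_h$ as an input item or by a compaction. A compaction turns two items into one, so there are at most $2N$ arrivals in the whole merge tree. Hence \ref{overflow}--\ref{contract} are applied $\O(N)$ times. Every tick raises some charge by $1$, so consecutive ticks eventually make a gap ready. The process therefore terminates.

The following invariants refer to a sketch together with all the merges that built it.

\begin{enumerate}[label=(I\arabic*)]
\item\label{minima} \textbf{\boldmath The item $\mu_h$ is the smallest that has arrived at level $h$, and $\mu_h\le\mu_{h+1}$.} A head never loses its minimum, and an item reaches level $h+1$ only through level $h$. It follows that all items ever inserted into $A_h$ exceed $\mu_h$, and those inserted into $D_t$ exceed $\mu_{Jt}$.

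\item\label{total} \textbf{\boldmath The items that have arrived at any one level have total weight at most $n$.} Indeed, compactions preserve weight. In particular, $Q_h$ has overflowed only if $2^h<n/k$.

\item\label{overlap} \textbf{\boldmath When a tick starts, no gap is ready, and every $y\in\mathcal U$ lies in at most $k/2$ active gaps of each level class and in at most one gap of each digest class.}
At that time none of \ref{overflow}--\ref{contract} applies, which gives the first claim. Suppose that $y$ lies in an active gap $[x,x')$ of $A_h$. Then $x'$ is the left endpoint of another gap, so $x'<\mu_{h+\Delta}$ by \ref{compact}. Thus $\mu_h<y<\mu_{h+\Delta}$. By \ref{minima}, any two levels with this property differ by less than $\Delta=Jk/2$, so a class has at most $k/2$ of them. By \ref{truncate}, the items of $D_t$ lie strictly between $\mu_{Jt}$ and $\mu_{J(t+2)}$. These ranges are disjoint for different $t$ of the same parity.

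\item\label{units} \textbf{\boldmath Each unit of weight in $D_t$ visits at most $3J$ items.} Here we view an item of weight $w$ as carrying $w$ units, which move to the other endpoint when the item is deleted by a contraction. Each move at least doubles the weight of the item carrying the unit. This weight starts at $2^{Jt}$, and by \ref{freeze} it is below $2^{J(t+2)}$ before every move. So a unit moves at most $2J$ times.
\end{enumerate}

To state the two key properties of charged lists, we imagine that all single-item sketches exist at the start and that the merges are executed one after another in a fixed order. A \emph{step} is the union of two sketches or one application of a rule, and a \emph{moment} is a state before or after a step. From now on, the name of a list or class stands for all its instances in all sketches. Counts are accumulated over the whole execution up to the moment considered.

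Fix a query $y$. As in~\cite{ReqSketch,DV25}, the items $x\le y$ are called \emph{important}. A compaction or contraction is \emph{important} if its gap contains $y$.

\begin{obs}[Payments]\label{payments}
For every list, the total price of the gaps used by important paid compactions or important contractions is at most the total charge that ticks have added to gaps of this list containing $y$.
\end{obs}

\begin{proof}
Consider the sum of $u(y)$ over the existing instances of the list. It starts at zero, stays nonnegative, and grows only by ticks. Each of the operations in question deletes a cheapest endpoint of a ready gap containing $y$, which lowers the sum by at least the price of the gap.
\end{proof}

For a list $\Lambda$, let $P_\Lambda$ be the total price of all important items inserted into $\Lambda$ so far. A deleted item is counted with its price at the time of deletion, and any other item with its current price. Call a gap \emph{low} if both its endpoints are important.

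\begin{lemma}[Deposits]\label{deposit}
At every moment, the total charge that ticks have added to low gaps of $\Lambda$ is at most $5P_\Lambda$.
\end{lemma}

\begin{proof}
We use only that a tick starts with no ready gap and adds at most $1$ to each gap.

For the proof, we maintain a set of \emph{bars} in each instance of $\Lambda$. A bar is an interval $[x,x')$ whose endpoints are current items of the list, not necessarily adjacent, together with a nonnegative \emph{amount}. We keep two properties:
\begin{enumerate}[label=(P\arabic*)]
\item\label{cover} the bars covering any gap have total amount at most the charge of this gap;
\item\label{ends} the bars having $x$ as an endpoint have total amount at most $4c(x)$.
\end{enumerate}
Let $\Psi$ be the total amount of the bars with two important endpoints, over all instances. Initially there are no bars. On an insertion, a union, or an increase of a price we keep all bars, which preserves both properties and $\Psi$.

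When $x$ is deleted, we first remove the bars with endpoint $x$. Every remaining bar that covers a gap next to $x$ covers gaps on both sides of $x$. So these bars have total amount $\beta\le\min(u^-,u^+)$, and there are none if $x$ is the first or last item. We lower their amounts by $\min(\beta,c(x))$ in total, which ensures \ref{cover} for the new gap. Altogether we lose at most $5c(x)$, and only from bars whose right endpoint is at least $x$. Hence $\Psi$ drops by at most $5c(x)$ if $x$ is important, and it is unchanged otherwise.

On a tick, we replace all bars of the instance by one bar per gap, with amount equal to the new charge of the gap. This charge is less than the price of the gap plus one, hence at most twice the price. So both properties hold. Every old bar counted in $\Psi$ covers a low gap, so by \ref{cover} their total amount was at most the total old charge of the low gaps. Thus $\Psi$ grows by at least the charge that the tick adds to low gaps.

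The charge added to low gaps is therefore at most the current value of $\Psi$ plus five times the total price of the deleted important items. By \ref{ends}, $\Psi$ is at most four times the total price of the remaining important items.
\end{proof}

\begin{rem}[Time complexity]
Consecutive ticks of a class use the same sections, so they can be performed together. A direct implementation thus takes amortized time $\O(s\log s)$ per input item, where $s$ is the space bound. This is slower than the updates of~\cite{ReqSketch,DV25}.
\end{rem}

\section{Analysis}\label{analysis}

Our main theorem follows from the space bound in Lemma~\ref{space} and the error bound in Lemma~\ref{final}.

\begin{thm}\label{mainthm}
Let $0<\eps<1$ and $0<\delta\le1/2$. The sketch of Section~\ref{description} is comparison-based and uses no advance knowledge of the input size. For every input of $N$ items, every merge tree, and every $y\in\mathcal U$,
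$$
\pr\Bigl[\,|\estrank(y)-\rank(y)|>\eps\rank(y)\Bigr]<\delta .
$$
For every outcome of the random bits, the size of the sketch is
$$
\O\left(\eps^{-1}\cdot\log(\eps N)\cdot\log\log\delta^{-1}\right).
$$
\end{thm}

\subsection{The space bound}

\begin{lemma}[The space bound]\label{space}
A sketch of $n$ items takes $\O(Jk\log(n/k))$ words, and so does the merge that creates it.
\end{lemma}

\begin{proof}
By \ref{total}, there are $\O(B)$ nonempty levels and bands. When a merge ends, each head and each frozen set has at most $k$ items. No class is full, so there are fewer than $J\cdot kB+2\cdot JkB$ active gaps, and each list has at most two more items than active gaps. This gives $\O(JkB)$ items. Weights are at most $n$ and prices at most $n^2$. No gap is ready, so every charge is a multiple of $2^{-B}$ below $n^2$. Each of these numbers therefore fits in $\O(1)$ words.

During a merge, every compaction lowers the number of items on the levels by one. So the number of arrivals during the merge, and hence the number of new copies in the digests, is linear in the size of the two merged sketches.
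\end{proof}

\subsection{The error bound}

Fix $y$ and write $R=\rank(y)$. An important item leaves a head only if this head contains more than $k$ important items. If $R\le k$, all important items thus stay in $Q_0$, band $0$ is usable, and the answer is exact. From now on we assume $R>k$.

Let $M_h$ be the total weight of the important items that have arrived at level $h$, so that $M_0=R$. Let $E_t$ be the total weight moved by important contractions in $D_t$. Then
\begin{equation}\label{prices}
P_{A_h}\le2^{\lfloor h/J\rfloor}M_h
\qquad\text{and}\qquad
P_{D_t}\le3J\cdot2^t\,(M_{Jt}+E_t).
\end{equation}
The first bound is immediate. For the second, note that $P_{D_t}/2^t$ is the number of visits of units to important items. A unit making such a visit was either inserted with an important item or moved by an important contraction, and \ref{units} bounds its number of visits.

\begin{defn}[Cost]
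The \emph{cost} of a tick is the largest charge that it adds to a gap containing $y$, or $0$ if there is no such gap. For a class $\cls$, let $T_\cls$ be the total cost of its ticks.
\end{defn}

\begin{lemma}[Cost of a class]\label{cost}
At every moment, a class $\cls$ with section size $K$ satisfies
$$
T_\cls\le\frac{2R}{k}+\frac{20}{K}\sum_{\Lambda\in\cls}P_\Lambda .
$$
\end{lemma}

\begin{proof}
Consider a tick whose cost is attained in a section $b\ge2$. All gaps of section $b-1$ have an important left endpoint. By \ref{overlap}, at most $K/2$ of them contain $y$, so at least $K/2$ are low. Each of these receives half of the cost. By Lemma~\ref{deposit}, all such ticks together cost at most $\frac4K\cdot5\sum_\Lambda P_\Lambda$. It remains to show that the ticks whose cost is attained in section $1$ cost at most $2R/k$.

We claim that $\cls$ has at most $30(n/k)^2$ ticks within any subtree of the merge tree with $n$ leaves. Apply Lemma~\ref{deposit} and \eqref{prices} to this subtree, with its largest item as the query. Then every gap is low and $E_t=0$. By \ref{total}, we have $M_h\le n$, and the values $2^t$ of the bands whose lists are used sum to at most $2n/k$. The class has at most one list in each band. So its total price is at most $2n^2/k$ for a level class and $6Jn^2/k$ for a digest class. Every tick adds at least $K$ to the charges, and the claim follows.

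A tick has positive cost only in a node of the merge tree with more than $k$ important items in its subtree. The minimal such nodes have disjoint subtrees, so all such nodes are covered by at most $R/k$ paths to the root. On one path, consider the nodes with $2^{i-1}<n/k\le2^i$, for some $i\ge1$. They all lie in the subtree of the highest of them, so they perform at most $30\cdot4^i$ ticks of $\cls$. Each of these ticks adds $2^{1-B}=2^{-3i-4}$ to a gap of section $1$. The path thus contributes at most $\sum_{i\ge1}30\cdot4^i\cdot2^{-3i-4}<2$.
\end{proof}

We first apply this to the levels. Let $m_h$ and $f_h$ be the numbers of important paid and important free compactions on level $h$. Observation~\ref{payments} gives $2^{\lfloor h/J\rfloor}2^hm_h\le T_\cls$ for the class $\cls$ of $A_h$. By Lemma~\ref{cost} and \eqref{prices},
\begin{equation}\label{paid}
2^hm_h\le\frac{2R}{k}+\frac{20}{k}\sum_j2^jM_{h+jJ},
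\end{equation}
where $j$ ranges over the integers, of either sign, for which an important item has entered $A_{h+jJ}$.

An important compaction on level $h$ changes the total weight of important items on the levels by $+2^h$ or $-2^h$, according to its coin. Other compactions do not change it. Let $X_h$ be the sum of these changes on level $h$, and let $Z_h=\sum_{\ell<h}X_\ell$. Let $W_h$ be the current weight of the important items in $Q_h$ and $A_h$. Then
\begin{equation}\label{conservation}
M_{h+1}=M_h-W_h+X_h,\qquad\text{and so}\qquad M_h+\sum_{\ell<h}W_\ell=R+Z_h .
\end{equation}

\begin{defn}[Critical level and good moments]
Let $H=\lceil\log(R/k)+J/4\rceil$ and $h_0=\max(0,H-J)$. A moment is \emph{good} if $|Z_h|\le\eps R/2$ holds for all $h\le h_0$ at this moment and at all earlier ones.
\end{defn}

By \eqref{conservation}, at a good moment we have
\begin{equation}\label{lowmass}
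M_h\le2R\qquad\text{for all }h\le h_0 .
\end{equation}
The next lemma controls the levels above $h_0$ for all outcomes of their coins.

\begin{lemma}[High levels]\label{high}
At every good moment, $M_h<2^{J/4}R$ for all $h\le H$, and no important item has entered $A_H$ or any level above $H$.
\end{lemma}

\begin{proof}
We use induction over the moments. The statement holds at the start. Consider a later good moment. At the preceding one we had $M_H<2^{J/4}R\le2^Hk$, so fewer than $k$ important items had arrived at level $H$. Now at most $k$ have arrived, and hence none of them has left $Q_H$. This proves the second claim.

For $h\le h_0$, the first claim follows from \eqref{lowmass}. Let $h_0\le h<H$. Since $h+\Delta>H$, we have always had $\mu_{h+\Delta}>y$, so $f_h=0$. Since $h+J\ge H$, the sum in \eqref{paid} has no term with $j>0$. The terms with $j<0$ belong to levels below $h_0$, and by \eqref{lowmass} they sum to at most $2R$. Thus $|X_h|\le2^hm_h\le\frac{20}{k}(M_h+3R)$, and \eqref{conservation} gives
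$$
M_{h+1}+3R\le(1+20/k)\,(M_h+3R).
$$
Starting from $M_{h_0}\le2R$, we get $M_h<5R\,(1+20/k)^J$ for $h_0\le h\le H$. This is at most $2^{J/4}R$, because $5\le2^{J/8}$ and $1+20/k\le2^{1/8}$.
\end{proof}

\begin{lemma}[Low levels]\label{low}
The final moment is good with probability greater than $1-\delta$.
\end{lemma}

\begin{proof}
If $h_0=0$, every moment is good, since $Z_0=0$. So let $h_0=H-J>0$. Consider a good moment and a level $\ell=H-i<h_0$. By Lemma~\ref{high}, the sum in \eqref{paid} for level $\ell$ has only terms with $j<i/J$, and
$$
2^\ell m_\ell\le\frac{2R}{k}+\frac{40}{k}\cdot2^{i/J}\cdot2^{J/4}R\le42\cdot2^{i/J}\cdot2^H .
$$
An important free compaction on level $\ell$ requires $\mu_{\ell+\Delta}\le y$. So $f_\ell>0$ implies $i\ge\Delta$, and then $2^{i/J}\ge2^{k/2}\ge k$. Each such compaction removes an important item from level $\ell$, which gives $2^\ell f_\ell\le M_\ell\le2R$. In all cases, $2^\ell f_\ell\le2\cdot2^{i/J}\cdot2^H$.

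At most one step starts at a good moment and ends at a moment that is not good. Hence the number of important compactions on level $\ell$ that \emph{start} at a good moment is always at most $45\cdot2^{i/J}\cdot2^{H-\ell}$.

Now fix $h=H-j\le h_0$, so that $j\ge J$. Number all compactions of the execution in order, and let $\sigma_r=1$ if the $r$-th one promotes its smaller item and $\sigma_r=-1$ otherwise. Put $a_r=2^\ell$ if the $r$-th compaction exists, is important, is on a level $\ell<h$, and starts at a good moment. Otherwise put $a_r=0$. Then $a_r$ is determined by the earlier coins, and always
$$
\sum_ra_r^2\le45\cdot4^H\sum_{i>j}2^{-i+i/J}
\le90\cdot4^H\cdot2^{-3j/4}
\le360\cdot2^{-j/4}\,\frac{R^2}{k^2}
\le2^{-j/4}\,\frac{\eps^2R^2}{8}.
$$
The third inequality uses $4^H\le4\cdot2^{J/2}R^2/k^2$ and $j\ge J$. By Fact~\ref{azuma}, some partial sum of $\sum_ra_r\sigma_r$ exceeds $\eps R/2$ in absolute value with probability at most $2\exp(-2^{j/4})$.

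At the first moment that is not good, $Z_h$ is such a partial sum for some $h\le h_0$. Since $2^{J/4}\ge32\log\delta^{-1}\ge32$, this moment exists with probability at most
$$
\sum_{j\ge J}2\exp(-2^{j/4})\le4\exp(-2^{J/4})\le4\delta^{32}<\delta .
$$
This proves the lemma.
\end{proof}

We now turn to the digests. In the rest of this section, all quantities refer to the final moment.

\begin{lemma}[Error of a digest]\label{digest}
Suppose that the final moment is good, $Jt\le h_0$, and $y<\mu_{J(t+2)}$. Then $E_t\le\eps R/2$.
\end{lemma}

\begin{proof}
Let $\cls$ be the class of $D_t$. By \ref{minima}, no important item has entered $D_{t+2},D_{t+4},\dots$. So only the digests $D_\tau$ with $\tau\in\{t,t-2,\dots\}$ matter, and the sums below range over these $\tau$. By \ref{overlap}, a tick of $\cls$ adds charge to at most one gap containing $y$. Observation~\ref{payments} therefore gives $\sum_\tau2^\tau E_\tau\le T_\cls$. Using Lemma~\ref{cost} with $K=Jk$, together with \eqref{prices} and \eqref{lowmass}, we obtain
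$$
T_\cls\le\frac{2R}{k}+\frac{60}{k}\sum_\tau2^\tau(2R+E_\tau)\le\frac{162\cdot2^tR}{k}+\frac{60}{k}\,T_\cls .
$$
As $k\ge512/\eps$, it follows that $E_t\le2^{-t}T_\cls\le256R/k\le\eps R/2$.
\end{proof}

\begin{lemma}[Final error estimate]\label{final}
If the final moment is good, then $|\estrank(y)-R|\le\eps R$. In particular, this holds with probability greater than $1-\delta$.
\end{lemma}

\begin{proof}
We first show that band $t_0=\lfloor h_0/J\rfloor$ is usable. We have $J(t_0+2)>h_0+J\ge H$, so $y<\mu_{J(t_0+2)}$ by Lemma~\ref{high}. By \eqref{lowmass} and Lemma~\ref{digest}, the important items of $F_{t_0}$ have total weight at most
$$
M_{Jt_0}+E_{t_0}\le3R<k\cdot2^H<k\cdot2^{J(t_0+2)} .
$$
Each has weight at least $2^{J(t_0+2)}$, so there are fewer than $k$ of them.

The query thus uses a band $t\le t_0$, and Lemma~\ref{digest} applies to $t$ as well. No important item was truncated from $D_t$, because $y<\mu_{J(t+2)}$ has held in all sketches by \ref{minima}. No important item was discarded from $F_t$, because $F_t$ would have contained at least $k$ important items ever after. So the weight of the important items in $D_t$ and $F_t$ differs by at most $E_t$ from the weight of the important items inserted into $D_t$. The latter equals $M_{Jt}$ minus the weight of the important items in $Q_{Jt}$. Consequently, $\estrank(y)$ is within $E_t$ of
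$$
M_{Jt}+\sum_{\ell<Jt}W_\ell=R+Z_{Jt},
$$
and $|\estrank(y)-R|\le E_t+|Z_{Jt}|\le\eps R$. The probability bound is Lemma~\ref{low}.
\end{proof}

\section{A matching lower bound}\label{lower}

We use the comparison model of~\cite{CV20}, with random bits and rank queries. The algorithm stores some of the input items and has unlimited additional memory, which holds no items. A discarded item cannot be recovered. Once the random bits are fixed, the behavior of the algorithm depends only on the outcomes of comparing each new item, and finally the query, with the items stored at that time. The algorithm may know $N$, and we assume $|\mathcal U|>2N$.

\begin{thm}\label{lowerthm}
Let $0<\eps\le2^{-13}$, $0<\delta\le1/3$, and $N\ge16/\eps$. Suppose that a comparison-based streaming algorithm satisfies $\pr\bigl[|\estrank(y)-\rank(y)|>\eps\rank(y)\bigr]\le\delta$ for every stream of length $N$ and every $y$. Then on some stream of length $N$, at some time, the expected number of stored items is
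$$
\Omega\left(\eps^{-1}\cdot\log(\eps N)\cdot\min\{\log\log\delta^{-1},\,\log(\eps N)\}\right).
$$
\end{thm}

By taking the median of a constant number of copies, we may assume $\delta\le2^{-10}$. Set
$$
L=\lfloor\tfrac12\log(\eps N)\rfloor-1,\qquad d=\min\{L,\ \lfloor\log\log\delta^{-1}\rfloor-2\},\qquad\gamma=256\eps .
$$
Then $L,d\ge1$, $\gamma\le1/32$, and $\delta\cdot4^{2^d}\le\sqrt\delta\le1/32$.

\subsubsection*{The random stream}
Take $L$ complete binary trees of height $d$. Each leaf of tree $i\in\{1,\dots,L\}$ is an increasing batch of $2^i\lceil1/\eps\rceil$ items. We identify a node $v$ with the set of items in its leaves, and denote its left and right child by $v_0$ and $v_1$. The stream has $2^d$ \emph{rounds}, and round $r$ presents the $r$-th leaf of every tree. A node \emph{ends} when the round of its last leaf ends. The rounds contain at most $2^{d+L+2}/\eps\le N$ items, and we pad the stream to length $N$ with an increasing sequence of larger items.

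All items of tree $i$ are smaller than those of tree $i+1$. To define the order within a tree, we give each node $v$ a \emph{cut} $z_v\in\{0,\dots,|v|\}$, meaning the position just after the $z_v$ smallest items of $v$. The order on an inner node $v$ is obtained by inserting all of $v_1$ into $v_0$ at the cut $z_{v_0}$.

Draw $\xi_v\in\{0,\dots,|v|\}$ uniformly and independently for all nodes. Each node has one of two fixed types. A \emph{fresh} node has $z_v=\xi_v$, and an \emph{inherited} node has $z_v=z_{v_0}+z_{v_1}$. All leaves are fresh.

To choose the types, consider the items of $v$ that are stored when $v$ ends. They split the possible cuts of $v$ into intervals, two cuts being in the same interval if no stored item of $v$ lies between them. Let $I_v$ be the interval containing $\xi_v$, and define
$$
\ell_v=|I_v|-1,\qquad a_v=\ex\bigl[\min(\ell_v,\gamma|v|)\bigr].
$$
The expectation is over all the variables $\xi$ and the random bits of the algorithm. Put $g_v=a_v$ for a leaf and $g_v=\max(a_v,\,g_{v_0}+g_{v_1})$ for an inner node. We make $v$ fresh if $g_v=a_v$, and inherited otherwise.

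This definition is not circular. The order of the items in rounds $1,\dots,r$ depends only on the types and variables of nodes that end before round $r$. So we can choose the types in the order in which the nodes end, children before parents. For the same reason, $\xi_v$ is independent of the stream and the execution up to the end of $v$.

\begin{lemma}[Correctness forces short intervals]\label{short}
Let $\rho$ be the root of one of the trees. For each height $j$, the values $a_v$ of its nodes of height $j$ sum to at most $\gamma|\rho|/16$.
\end{lemma}

\begin{proof}
By the definition of $g$, the sum is at most $g_\rho$. Let $\mathcal F$ be the set of fresh nodes of this tree with no fresh proper ancestor. These nodes partition $\rho$, there are at most $2^d$ of them, and
$$
g_\rho=\sum_{v\in\mathcal F}a_v,\qquad z_\rho=\sum_{v\in\mathcal F}\xi_v .
$$
Let the query $y$ lie at the cut $z_\rho$, above all lower trees and below all higher trees and the padding. Then $\rank(y)$ is a constant plus $z_\rho$, and $\rank(y)\le2|\rho|$.

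The cut of an inherited node $w$ splits $w_0$ at $z_{w_0}$ and $w_1$ at $z_{w_1}$, and all of $w_1$ lies at the cut $z_{w_0}$ of $w_0$. By induction along the ancestors of $v\in\mathcal F$, the query and all items of $\rho$ that come after $v$ in the stream therefore lie at the cut $\xi_v$ of $v$.

Fix the random bits and all $\xi_w$ with $w\notin\mathcal F$. This fixes the order within the other trees and within each $v\in\mathcal F$. Take any outcome of $(\xi_v)_{v\in\mathcal F}$ and replace it by another point of the box $\prod_{v\in\mathcal F}I_v$. The only comparisons that could change are between an item $x$ of some $v\in\mathcal F$ and either the query or an item of $\rho$ that comes after $v$. Such an $x$ was stored when $v$ ended, so it lies on the same side of all cuts in $I_v$. By induction over time, the execution, the intervals $I_v$, and the answer do not change. Hence these boxes partition the outcomes. Conditioned on a box, the answer is fixed, and the $\xi_v$ are independent and uniform in $I_v$.

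Let $U=\sum_{v\in\mathcal F}\ell_v$. With conditional probability at least $1/4$, the variable $\xi_v$ is at least $\ell_v/4$ above the midpoint of $I_v$. So with conditional probability at least $4^{-2^d}$, the rank of $y$ is at least $U/4$ above its conditional mean. The same holds for being $U/4$ below the mean. In one of these two events the error is at least $U/4$, which exceeds $\eps\rank(y)$ if $U>8\eps|\rho|$. It follows that $\pr[U>8\eps|\rho|]\le\delta\cdot4^{2^d}\le1/32$, and thus
$$
g_\rho\le\ex\bigl[\min(U,\gamma|\rho|)\bigr]\le8\eps|\rho|+\gamma|\rho|/32=\gamma|\rho|/16 .
$$
This proves the lemma.
\end{proof}

For an inner node $v$, let $s_v$ be the number of items of $v_0$ that are stored when $v$ ends.

\begin{lemma}[Short intervals need space]\label{needspace}
In each tree and for each height $j\ge1$, the average of $\ex[s_v]$ over the nodes $v$ of height $j$ is at least $1/(32\gamma)$.
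\end{lemma}

\begin{proof}
Condition on the stream and the execution up to the end of $v$, and suppose that $s_v\le1/(16\gamma)$. In the order of $v$, the items of $v_0$ that are not stored form at most $s_v+2\le1/(8\gamma)$ maximal contiguous runs. The runs shorter than $\gamma|v|$ contain at most $|v|/8$ items in total. Also $s_v\le|v|/8$, since $|v|\ge1/\eps$. So the other runs contain at least $|v|/4$ items. A run of $\lambda$ items has $\lambda+1$ cuts, all in one interval, and different runs share no cut. Hence $\ell_v\ge\gamma|v|$ with conditional probability at least $1/4$. We conclude that
$$
a_v\ge\tfrac14\,\gamma|v|\cdot\pr\bigl[s_v\le1/(16\gamma)\bigr].
$$
By Lemma~\ref{short}, the average of this probability over the nodes of height $j$ is at most $1/4$. The average of $\ex[s_v]$ is thus at least $\frac34\cdot\frac1{16\gamma}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lowerthm}]
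Choose a round $r$ uniformly at random. For each tree and each height $j\in\{1,\dots,d\}$, let $v$ be the ancestor of the $r$-th leaf at height $j$. This node is uniform among the nodes of its height, and given $v$, the leaf lies in $v_1$ with probability $1/2$. In that case, at least $s_v$ items of $v_0$ are stored at the end of round $r$, because all of $v_0$ has been presented and discarded items do not return. For a given $r$, the sets $v_0$ obtained in this way are pairwise disjoint. By Lemma~\ref{needspace}, the expected number of stored items is at least $Ld/(64\gamma)=2^{-14}Ld/\eps$. Some fixed round and some fixed stream attain this bound.
\end{proof}

\section{Deterministic sketches}\label{deterministic}

\subsection{Optimal space for relative error}

\begin{thm}\label{detthm}
Given $0<\eps<1$ and $\bar N\ge1/\eps$, there is a deterministic, comparison-based, fully mergeable sketch for inputs of at most $\bar N$ items that has size $\O(\eps^{-1}\log^2(\eps\bar N))$ and satisfies $|\estrank(y)-\rank(y)|\le\eps\rank(y)$ for all $y$. On streams, space $\O(\eps^{-1}\log^2(\eps N))$ suffices without any advance knowledge of $N$.
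\end{thm}

\begin{proof}
Use the sketch of Section~\ref{description} with $J=20+4\lceil\log(\eps\bar N)\rceil$. Apart from Lemma~\ref{low}, the analysis needs only $J\ge20$. For every query we now have $H\le J$, so $h_0=0$ and every moment is good. The error bound of Lemma~\ref{final} thus holds for all outcomes of the coins, and we may fix them arbitrarily. Lemma~\ref{space} gives the size.

For a stream of unknown length we use the standard squaring trick; see~\cite{ReqSketch}. Split the stream into parts of lengths $\lceil2^{2^i}/\eps\rceil$ for $i=0,1,\dots$, sketch each part separately, and add the estimates. The sizes $\O(4^i/\eps)$ sum to $\O(\eps^{-1}\log^2(\eps N))$.
\end{proof}

Theorems~\ref{mainthm} and~\ref{detthm} together match Theorem~\ref{lowerthm} in its entire range.

\subsection{Optimal space for additive error}

\begin{thm}\label{addthm}
Given $0<\eps<1$ and $\bar N\ge1/\eps$, there is a deterministic, comparison-based, fully mergeable sketch of size $\O(\eps^{-1}\log(\eps\bar N))$ that satisfies $|\estrank(y)-\rank(y)|\le\eps N$ for all $y$ on every input of $N\le\bar N$ items.
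\end{thm}

\begin{proof}
The sketch is one charged list in which prices equal weights and input items have weight $1$. Let $K=\lceil5\eps^{-1}(\log(\eps\bar N)+2)\rceil$. After uniting two lists, we repeat the following. If some gap is ready, we contract it as in \ref{contract}. Otherwise, if there are at least $K$ gaps, we perform a tick that adds $1$ to every charge. If neither applies, we stop. The estimate $\estrank(y)$ is the weight of the items $x\le y$.

Let $T$ be the number of ticks in the whole merge tree. By Observation~\ref{payments}, the error of every query is at most $T$, so we may assume $T\ge1$. No charge ever exceeds $T$, so only items of weight at most $T$ are deleted. As in \ref{units}, each unit of weight therefore visits at most $\log T+2$ items. Lemma~\ref{deposit}, with the largest item as the query, gives $KT\le5N(\log T+2)$. Hence
$$
\frac{T}{\log T+2}\le\frac{\eps N}{\log(\eps\bar N)+2}.
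$$
The left side is increasing for $T\ge1$, so $T\le\eps\bar N$. Using this bound in the denominator on the left yields $T\le\eps N$.
\end{proof}

\section{Conclusions}\label{conclusions}

In the comparison model, estimating ranks with relative error takes space
$$
\Theta\left(\eps^{-1}\cdot\log(\eps N)\cdot\min\{\log\log\delta^{-1},\,\log(\eps N)\}\right),
$$
and full mergeability costs only a constant factor over streaming.

Three questions remain. Our deterministic sketches need an upper bound on the input size when they are merged, and we do not know whether this can be avoided at the same space. Our constants and update time are considerably worse than those of ReqSketch, so a practical version would need further work, for example compacting many gaps at once. Finally, the lower bound concerns only comparison-based algorithms, and it leaves open whether the factor $\log\log\delta^{-1}$ is needed when the items are integers from a known range.

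\begin{thebibliography}{CKMS06}

\bibitem[ACH+13]{ACH13}
P.~K. Agarwal, G.~Cormode, Z.~Huang, J.~M. Phillips, Z.~Wei, and K.~Yi.
\emph{Mergeable summaries}. ACM Transactions on Database Systems 38(4), 2013.

\bibitem[CKL+23]{ReqSketch}
G.~Cormode, Z.~Karnin, E.~Liberty, J.~Thaler, and P.~Vesel\'y.
\emph{Relative error streaming quantiles}. Journal of the ACM 70(5), 2023. arXiv:2004.01668.

\bibitem[CKMS06]{CKMS06}
G.~Cormode, F.~Korn, S.~Muthukrishnan, and D.~Srivastava.
\emph{Space- and time-efficient deterministic algorithms for biased quantiles over data streams}. PODS 2006.

\bibitem[CV20]{CV20}
G.~Cormode and P.~Vesel\'y.
\emph{A tight lower bound for comparison-based quantile summaries}. PODS 2020. Revised version, with a corrected proof for relative error: arXiv:1905.03838.

\bibitem[DV25]{DV25}
T.~Domes and P.~Vesel\'y.
\emph{Relative error streaming quantiles with seamless mergeability via adaptive compactors}. arXiv:2511.17396, 2025.

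\bibitem[DV26]{DV26}
T.~Domes and P.~Vesel\'y.
\emph{Almost optimal relative error streaming quantiles with full mergeability}. arXiv:2610.18347, 2026.

\bibitem[GK01]{GK}
M.~Greenwald and S.~Khanna.
\emph{Space-efficient online computation of quantile summaries}. SIGMOD 2001.

\bibitem[GSW24]{GSW24}
M.~Gupta, M.~Singhal, and H.~Wu.
\emph{Optimal quantile estimation: beyond the comparison model}. FOCS 2024. arXiv:2404.03847.

\bibitem[GSWY25]{GSWY25}
E.~Gribelyuk, P.~Sawettamalya, H.~Wu, and H.~Yu.
\emph{Near-optimal relative error streaming quantile estimation via elastic compactors}. SODA 2025. arXiv:2411.01384.

\bibitem[KLL16]{KLL}
Z.~Karnin, K.~Lang, and E.~Liberty.
\emph{Optimal quantile approximation in streams}. FOCS 2016. arXiv:1603.05346.

\bibitem[MRL98]{MRL}
G.~S. Manku, S.~Rajagopalan, and B.~G. Lindsay.
\emph{Approximate medians and other quantiles in one pass and with limited memory}. SIGMOD 1998.

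\bibitem[You02]{You02}
N.~E. Young.
\emph{On-line file caching}. Algorithmica 33(3), 2002.

\bibitem[ZW07]{ZW07}
Q.~Zhang and W.~Wang.
\emph{An efficient algorithm for approximate biased quantile computation in data streams}. CIKM 2007.

\end{thebibliography}

\end{document}
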